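\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}
\title{Spatial mixing and approximation algorithms\\for four- and five-colorings of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the uniform distribution on proper $q$-colorings of $\Z^2$ exhibits strong spatial mixing on rectangles for $q=4$ and $q=5$. The property was known to hold for $q\ge6$ and to fail for $q\le3$, so this settles the two remaining cases. It follows that the Gibbs measure is unique, and that the colorings of a rectangular grid with any boundary condition can be counted by an FPTAS and sampled in time $O(n\log n)$.

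The proof rests on a new criterion for spin systems on $\Z^2$, which also covers the hard core model and needs no monotonicity. If the largest eigenvalue of the transfer matrix accounts for $95\%$ of the partition function of a single torus of aspect ratio $4:3$, then strong spatial mixing holds. Unlike criteria based on self-avoiding walks or on block couplings, this one involves no worst case boundary condition. We verify it by hand; the largest matrix needed is $3\times3$ for five colors and $11\times11$ for four.
\end{abstract}

\section{Introduction}
\subsection{Background}
A spin system has \emph{strong spatial mixing} if the effect of changing one boundary spin decays exponentially with distance, whatever the other boundary spins are. On a lattice this property yields a unique Gibbs measure, rapidly mixing Markov chains and deterministic approximate counting. One would therefore like to prove it wherever it is true.

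The known methods stop well short of this. For the hard core model, Weitz~\cite{Weitz} compared a graph with its tree of self-avoiding walks. Sinclair, Srivastava and Yin~\cite{SSY} showed how to exploit the growth rate of that tree, the \emph{connective constant}, and obtained better bounds on several lattices. With \v{S}tefankovi\v{c}~\cite{SSSY} they reached activity $2.538$ on $\Z^2$. The predicted threshold is about $3.796$, while the tree itself loses strong spatial mixing above $3.4$~\cite{VVY}. The other standard tool is a finite-size criterion of Dobrushin--Shlosman type~\cite{DS}. It requires a maximum over all boundary conditions of a box, and so can be checked only on very small boxes.

The gap is especially stark for proper $q$-colorings of $\Z^2$, where Weitz's reduction is not available. Starting from the general bound $q>8$~\cite{Jerrum,SS}, mixing was established for $q\ge7$~\cite{SS,BDGJ,GMP} and then, by computer, for $q=6$~\cite{AMMV,GJMP}. It fails for $q\le3$, where a boundary condition can determine the entire coloring. Simulations indicate that four colors already give a disordered system~\cite{FS}, and mixing is conjectured for all $q\ge4$. As far as we know, the cases $q=4$ and $q=5$ have remained open.

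Numerical evidence of this kind is usually collected on tori, which have no boundary at all. This raises a general question: can a computation on one torus certify mixing under \emph{every} boundary condition?

\subsection{Contributions}
We show that it can, and we use this to resolve the two open cases. A \emph{rectangle} is an axis-parallel box in $\Z^2$ with at least two sites on each side. A boundary condition may leave any of the boundary sites uncolored.

\begin{theorem}\label{thm:col}
For $q\in\{4,5\}$, proper $q$-colorings of $\Z^2$ have the following properties.
\begin{enumerate}
\item Strong spatial mixing holds on rectangles. In particular, the Gibbs measure is unique.
\item There is an FPTAS for the partition function of a rectangle with any boundary condition.
\item On a rectangle of $n$ sites with any boundary condition, a heat bath dynamics with windows of constant size comes within total variation distance $\epsilon$ of the Gibbs distribution in $O(n\log(n/\epsilon))$ steps.
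\end{enumerate}
\end{theorem}

\begin{remark}
For $q=4$ some restriction on the shape is necessary. If every site of a row sees the colors $1$ and $2$ above and below it, then the row must alternate between $3$ and $4$.
\end{remark}

Our criterion applies to any spin system with a symmetric nearest-neighbor interaction that is \emph{fillable}: every assignment to the neighbors of a $2\times2$ square can be extended to the square. This includes the hard core model, every model without hard constraints, and colorings with $q\ge4$. Let $Z(n,m)$ be the partition function of the torus obtained from $\Z^2$ by imposing the periods $(n,n)$ and $(m,-m)$. Then $Z(n,m)=\operatorname{Tr}T_n^m$ for a positive semidefinite transfer matrix $T_n$, whose largest eigenvalue we denote by $\Lambda_n$. Put
\[
\delta(n,m)=Z(n,m)/\Lambda_n^m-1 .
\]

\begin{theorem}\label{thm:crit}
If a fillable spin system satisfies $\delta(4N,3N)\le1/19$ for some integer $N\ge1$, then it has all three properties listed in Theorem~\ref{thm:col}.
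\end{theorem}

To check the hypothesis one need not work with $T_{4N}$. It is enough to have estimates for $T_N$ and a lower bound on the partition function per site, $\kappa$. Table~\ref{tab} shows the figures for colorings.

\begin{table}[h]
\centering
\begin{tabular}{cccccc}
\toprule
$q$&$N$&$\sqrt{\Lambda_N}$ at most&$\kappa$ at least&$\delta(4N,N)$ at most&$\delta(4N,3N)$ at most\\
\midrule
5&3&34.73&3.25&0.33&0.036\\
4&5&70.09&2.3359&0.37&0.051\\
\bottomrule
\end{tabular}
\caption{The criterion for $q$-colorings. The threshold is $1/19=0.0526\ldots$}\label{tab}
\end{table}

\begin{remark}
The proof uses compactness, so it gives no explicit decay rate or exponent for the FPTAS. For the hard core model, Theorem~\ref{thm:crit} provides a test that makes no use of the self-avoiding walk tree. We have not carried out the larger computation needed to apply it there, and we claim no new numerical bound for that model.
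\end{remark}

The proof of Theorem~\ref{thm:crit} has three stages. First, a torus can be read in two directions, and comparing the two readings shows that $\delta$ is roughly squared when the torus is doubled (Section~\ref{sec:torus}). Second, we glue a strip of a Gibbs measure to its mirror image. This turns the spectral bounds into bounds on mutual information, and shows that a boundary condition affects only a vanishing fraction of a large region (Section~\ref{sec:avg}). Third, we pass from these averaged statements to arbitrary boundary conditions (Section~\ref{sec:worst}). The key step there is that, up to a small additive error, a boundary condition at distance of order $L$ can raise probabilities by a factor only polynomial in $L$. Section~\ref{sec:col} verifies the criterion for colorings.

\subsection{Related work}
Martinelli, Olivieri and Schonmann~\cite{MOS} proved that weak mixing implies strong mixing on squares in two dimensions; see Ott~\cite{Ott} for a recent extension. We use their insight that a one-dimensional boundary layer cannot carry information far. Their hypothesis, however, already concerns all boundary conditions, and we do not use their theorem. Our last step, from bounded influence to exponential decay and rapid mixing, is the standard block coupling argument~\cite{DS,BD,DSVW}. The counting algorithm follows the approach of~\cite{GK,MP}.

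Ratios of torus partition functions are used in physics to count phases~\cite{BJ,GW}. Calkin and Wilf~\cite{CW} read grids and cylinders in two directions to bound $\kappa$, and we use their lower bound. Our gluing argument is an entropy version of reflection positivity~\cite{FILS}. Hadas and Peled~\cite{HP} recently used reflection positivity to carry long-range \emph{order} of the hard core model from a fixed torus to $\Z^d$; Theorem~\ref{thm:crit} carries disorder.

Extension properties of lattice colorings are studied by Alon, Brice\~no, Chandgotia, Magazinov and Spinka~\cite{ABCMS}. Three-colorings of planar regions can be sampled in polynomial time by a different method, based on height functions~\cite{LRS}.

\section{Preliminaries}
\subsection{Spin systems}
A \emph{spin system} consists of vertex weights $b:[q]\to(0,\infty)$ and a symmetric interaction $J:[q]^2\to[0,\infty)$. For colorings, $b=1$ and $J(i,j)=\mathbf 1[i\ne j]$. A \emph{boundary condition} $\tau$ for a finite set $V\subset\Z^2$ gives each site outside $V$ a value in $[q]\cup\{*\}$, where $J(*,\cdot)=1$. These values need not satisfy any constraint among themselves. The weight of $\sigma\in[q]^V$ is the product of $b$ over $V$ and of $J$ over all edges meeting $V$. The total weight is the partition function $Z_V^\tau$, and the normalized weight is the Gibbs distribution $\gamma_V^\tau$. Both depend on $\tau$ only through the outer boundary $\partial V$.

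A measure is \emph{Gibbs on $V$} if its conditional law on $V$, given the configuration $\sigma$ elsewhere, is $\gamma_V^\sigma$. A \emph{Gibbs measure} is Gibbs on every finite set. The letters $c,C$ denote positive constants that depend only on the spin system and may change from line to line.

\begin{definition}\textbf{(Strong spatial mixing).}
The system has \emph{strong spatial mixing on rectangles} if the following holds for every rectangle $R$ and every $A\subseteq R$. Whenever $\tau$ and $\tau'$ differ at a single site $y$, the marginals of $\gamma_R^\tau$ and $\gamma_R^{\tau'}$ on $A$ are within total variation distance $Ce^{-c\operatorname{dist}(y,A)}$.
\end{definition}

A \emph{block} is a $2\times2$ square of sites, and a set is \emph{fat} if it is a finite union of blocks. We assume throughout that the system is fillable, that is, $Z_B^\tau>0$ for every block $B$ and every $\tau$.

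\begin{lemma}\label{lem:fill}
\begin{enumerate}
\item[(a)] If $V$ is fat, then $e^{-C|V|}\le Z_V^\tau\le e^{C|V|}$ for every $\tau$.
\item[(b)] Let $Z_V^\tau>0$, and let $\tau'$ differ from $\tau$ at $k$ sites of $\partial V$. Suppose each neighbor of these sites in $V$ lies in a block contained in $V$. Then replacing $\tau$ by $\tau'$ changes the partition function by a factor of at most $e^{Ck}$. The same holds for the probability of any event determined at distance more than $3$ from the $k$ sites.
\item[(c)] Let $Z_V^\tau>0$ and $A\subseteq V$. Suppose each neighbor of $A$ in $V\setminus A$ lies in a block contained in $V\setminus A$. Let $\xi\in[q]^A$ have positive weight on the edges inside $A$ and on those from $A$ to $\partial V$. Then $\gamma_V^\tau(\sigma_A=\xi)\ge e^{-C|A|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), start from any assignment and refill the blocks one at a time. Each step makes all edges meeting the block positive and changes no other edge, so we end with a configuration of positive weight. For (b), cover the neighbors by at most $4k$ blocks in $V$, sum over the spins in these blocks first, and apply (a). For (c), cover the neighbors of $A$ by at most $4|A|$ blocks in $V\setminus A$, and condition on all spins outside $A$ and these blocks. By (a), the configurations extending $\xi$ have weight at least $e^{-C|A|}$. The total weight is at most $e^{C|A|}$.
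\end{proof}

By part (b) and the usual subadditivity argument, there is a number $\kappa$ such that $\log Z_V^\tau=|V|(\log\kappa+o(1))$ uniformly in $\tau$, as $V$ grows through fat sets with $|\partial V|=o(|V|)$. Cutting a torus open shows that tori have the same limit.

\subsection{Diagonal coordinates and transfer matrices}
Rotate and rescale the lattice so that its sites are the points $(i+\frac12,j)$ and $(i,j+\frac12)$ with $i,j\in\Z$. These are the midpoints of the edges of a unit \emph{grid}, and two sites are adjacent if they differ by $(\pm\frac12,\pm\frac12)$. The horizontal and vertical grid lines are called \emph{rows} and \emph{columns}. Each of them separates the lattice, and reflection in it is a symmetry. Every lattice edge lies in exactly one unit cell of the grid. A measure is \emph{invariant} if it is invariant under the translations of the grid.

A \emph{tile} is the set of sites in an open box $(i,i')\times(j,j')$ with integer corners and sides at least $2$. Its outer boundary consists of the sites on the four sides of the box. The four sites around a grid point form a block, so tiles are fat. Write $D_r$ for the tile $(-r,r)^2$. The word ``rectangle'' keeps its original meaning, so rectangles are tilted by $45^\circ$ relative to tiles.

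Absorb the vertex weights by setting $\tilde J(i,j)=b(i)^{1/4}J(i,j)b(j)^{1/4}$. For cyclic words $a,a'\in[q]^n$ define
\[
A_n(a,a')=\prod_{i=1}^n\tilde J(a_i,a'_i)\tilde J(a_{i+1},a'_i),\qquad T_n=A_nA_n^{\mathsf T}.
\]
Then $T_n$ is the transfer matrix from one row to the next on the cylinder of circumference $n$. The $n\times m$ torus has $2nm$ sites, and
\[
Z(n,m)=\operatorname{Tr}T_n^m=\operatorname{Tr}T_m^n=Z(m,n).
\]
Thus $\delta(n,m)=\sum_i\rho_i^m$, where the $\rho_i\in[0,1]$ are the eigenvalues of $T_n/\Lambda_n$ other than the first. For $m'\ge m$ and integers $k\ge1$ it follows that
\begin{equation}\label{eq:basic}
\delta(n,m')\le\min\{\delta(n,m),\,\delta(n,m)^{m'/m}\},\qquad Z(kn,m)\le Z(n,m)^k .
\end{equation}
Letting $k,m\to\infty$ in $Z(kn,m)\le(q^n\Lambda_n^m)^k$ gives
\begin{equation}\label{eq:lower}
\Lambda_n\ge\kappa^{2n}.
\end{equation}

\paragraph{Notation.}
We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. For sets of sites, $H(A)$ and $I(A;B)$ refer to the spins on them. The Wasserstein distance $\cW$ is the least expected number of disagreements in a coupling. We use Pinsker's inequality and the variational inequality $\nu(f)\le\KL(\nu\|\mu)+\log\mu(e^f)$. We also use Marton's inequality~\cite{Marton}: if $\pi$ is a product measure on $m$ coordinates, then $\cW(\nu,\pi)\le\sqrt{m\,\KL(\nu\|\pi)/2}$.

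\section{From one torus to all scales}\label{sec:torus}
In Sections~\ref{sec:torus}--\ref{sec:worst} we assume $\delta(4N,3N)\le1/19$, and we put $\cN=\{4N\cdot2^k:k\ge0\}$.

\begin{lemma}\label{lem:double}
For $n\in\cN$, the second eigenvalue of $T_n$ is at most $e^{-c}\Lambda_n$, and $\log\Lambda_n\le2n\log\kappa+Ce^{-cn}$.
\end{lemma}
\begin{proof}
Let $x_n=\delta(n,3n/4)$, and suppose $x=x_n\le1/19$. Put $y=\delta(2n,3n/4)$ and $z=\delta(2n,n)$. We have $Z(2n,3n/4)\le Z(n,3n/4)^2$ and $Z(2n,n)\ge\Lambda_n^{2n}$, so
\begin{equation}\label{eq:double}
\frac{1+y}{(1+z)^{3/4}}=\frac{Z(2n,3n/4)}{Z(2n,n)^{3/4}}\le(1+x)^2<1.1081 .
\end{equation}
Since $z\le y$, this gives $1+y\le(1+x)^8<2$. We also have $z\le y^{4/3}$. The function $(1+y)/(1+y^{4/3})^{3/4}$ increases on $[0,1]$ and exceeds $1.109$ at $y=0.6^3$. Hence $y\le0.6^3$, and so $z\le0.6y$. Now \eqref{eq:double} gives $1+y\le(1+x)^2(1+0.45y)$, whence $y\le4.1x$. Therefore
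\[
x_{2n}\le y^2\le17x_n^2 .
\]
As $17/19<1$, induction gives $x_n\le e^{-cn}$ on $\cN$. This proves the first claim.

Next, $\Lambda_n^{2n}\le Z(2n,n)=\Lambda_{2n}^n(1+z)$ gives
\[
\frac{\log\Lambda_n}{n}\le\frac{\log\Lambda_{2n}}{2n}+\frac{Cx_n}{n^2}.
\]
Since $x_n\to0$, the left side tends to $2\log\kappa$ along $\cN$. Summing over $n,2n,4n,\dots$ proves the second claim.
\end{proof}

Fix $n\in\cN$, let $\hat T=T_n/\Lambda_n$, and let $\psi\ge0$ be its top unit eigenvector. Let $F$ be a function of the sites from row $0$ to row $k$ of the cylinder. Define the matrix $\hat T_F$ by the same sum over configurations as $\hat T^k$, with the extra factor $F$. The formula $\mu_n(F)=\langle\psi,\hat T_F\psi\rangle$ defines an invariant Gibbs measure on the cylinder. Entrywise $|\hat T_F|\le\|F\|_\infty\hat T^k$, so $\|\hat T_F\|\le\|F\|_\infty$. Since $\|\hat T^s-\psi\psi^{\mathsf T}\|\le e^{-cs}$, we obtain
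\begin{equation}\label{eq:op}
\|\hat T^s\hat T_F\hat T^s\|\le|\mu_n(F)|+2e^{-cs}\|F\|_\infty .
\end{equation}
Let $\mu$ be a subsequential limit of the $\mu_n$. It is an invariant Gibbs measure on the plane. If local functions $F_1,\dots,F_m$ are supported in horizontal slabs at least $2s$ rows apart, then \eqref{eq:op} yields
\begin{equation}\label{eq:prod}
\Bigl|\mu\Bigl(\prod_jF_j\Bigr)\Bigr|\le\prod_j\bigl(|\mu(F_j)|+2e^{-cs}\|F_j\|_\infty\bigr).
\end{equation}

\section{Mixing on average}\label{sec:avg}
For an invariant measure and a bounded set $S\subset\mathbb R$, let $h(S)$ be the entropy per unit height of the sites with abscissa in $S$. Define the information rate $\iota(S;S')=h(S)+h(S')-h(S\cup S')$. These rates are limits of ordinary entropies, so they obey the usual entropy inequalities.

\begin{lemma}\label{lem:mirror}
The measure $\mu$ is the only invariant Gibbs measure. If $2M\in\cN$, it satisfies $\iota([-K,0];[M,M+K])\le Ce^{-cM}$ for every integer $K\ge0$.
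\end{lemma}
\begin{proof}
Let $\nu$ be any invariant Gibbs measure. Let $h_*$ be its entropy per cell and $u$ its mean log-weight per cell. Conditioning on the outside of a large tile shows that $h_*+u=2\log\kappa$. The increments $h([0,k+1])-h([0,k])$ decrease to $h_*$. Hence
\[
g(k)=h([0,k])-h(\{0\})-kh_*
\]
is non-negative and non-decreasing.

Sample the sites in $[0,M]\times[0,n]$ from $\nu$. Given the left and right sides, draw a second, conditionally independent sample. Reflect it and glue it to the first along both sides. This produces a configuration on a cylinder of circumference $2M$ and height $n$. As $n\to\infty$, its entropy plus its mean log-weight, divided by $n$, tends to
\[
2h([0,M])-h(\{0,M\})+2Mu=4M\log\kappa+\Delta_M,\qquad\text{where }\Delta_M=2g(M)+\iota(\{0\};\{M\})\ge0 .
\]

Let $f$ be a local function supported between rows $0$ and $k$, and let $M$ be large enough for a translate of $f$ to fit in the strip. Put $p=k+2s$. Let $G$ be the sum of $\lfloor n/p\rfloor$ translates of $f$, spaced $p$ rows apart in the first copy. By \eqref{eq:op}, the partition function of the cylinder with the extra factor $e^G$ is at most
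\[
q^{2M}\Lambda_{2M}^n\bigl(\mu_{2M}(e^f)+2e^{-cs}\|e^f\|_\infty\bigr)^{\lfloor n/p\rfloor}.
\]
The logarithm of a partition function is at least the entropy plus the mean log-weight of any random configuration. With Lemma~\ref{lem:double} this gives
\begin{equation}\label{eq:mirror}
p\Delta_M+\nu(f)\le Cpe^{-cM}+\log\bigl(\mu_{2M}(e^f)+2e^{-cs}\|e^f\|_\infty\bigr).
\end{equation}
Let $M\to\infty$ along the subsequence defining $\mu$, and then let $s\to\infty$. We get $\nu(f)\le\log\mu(e^f)$ for every local $f$. Replacing $f$ by $tf$ and letting $t\to0$ from both sides shows that $\nu=\mu$.

Taking $f=0$ and $s\to\infty$ in \eqref{eq:mirror} gives $\Delta_M\le Ce^{-cM}$. Since $g$ is non-decreasing, it vanishes identically. So the information rate between the slabs on the two sides of a column, conditional on that column, is zero. Applying this to columns $M$ and $0$ gives $\iota([-K,0];[M,M+K])=\iota(\{0\};\{M\})\le Ce^{-cM}$.
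\end{proof}

By uniqueness, $\mu$ has all the symmetries of the grid. We may therefore exchange rows and columns in \eqref{eq:prod} and in Lemma~\ref{lem:mirror}.

\begin{lemma}\label{lem:info}
Let $A$ and $B$ be finite sets on opposite sides of a horizontal or vertical slab of width $\ell$, and let $A$ lie in a square of side $n\ge1$. Then $I(A;B)\le Cn^2e^{-c\ell}$ under $\mu$.
\end{lemma}
\begin{proof}
We may assume that the slab is vertical and that $\ell$ is large. Let $A_j,B_j$ be the translates of $A,B$ by $(0,jp)$, for $1\le j\le m$. Subadditivity of conditional entropy gives
\[
m\,I(A;B)\le\Bigl[mH(A)-H\Bigl(\bigcup A_j\Bigr)\Bigr]+I\Bigl(\bigcup A_j;\bigcup B_j\Bigr).
\]
By Lemma~\ref{lem:mirror}, applied with some $M$ between $\ell/3$ and $\ell-1$, the last term is at most $Cmpe^{-c\ell}+o(m)$.

The bracket equals $\sum_jI(A_j;\bigcup_{i<j}A_i)$. There are at most $e^{Cn^2}$ configurations on $A_j$. Apply \eqref{eq:prod} with two factors, one of them the centered indicator of such a configuration. This shows that the joint law of $A_j$ and $\bigcup_{i<j}A_i$ is within total variation distance $t=e^{Cn^2-cp}$ of the product law. By the continuity of entropy, their mutual information is at most $C(n^2t+\sqrt t)$. This is at most $e^{-\ell}$ when $p$ is a large constant multiple of $n^2+\ell$. Divide by $m$ and let $m\to\infty$.
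\end{proof}

\begin{lemma}\label{lem:hamming}
For a square tile $V$ of side $L$, we have $\max_{\tau,\tau'}\cW(\gamma_V^\tau,\gamma_V^{\tau'})=o(L^2)$.
\end{lemma}
\begin{proof}
We first treat a boundary condition drawn from $\mu$. In a square tile $U$ of side $r$, place a square array of $m=\Theta(r^{3/2})$ tiles of side $\lfloor r^{1/4}\rfloor$, with gaps $\lfloor r^{1/8}\rfloor$. We call these \emph{patches}; they cover all but $o(r^2)$ sites of $U$. Let $\pi$ be the product of their marginals under $\mu$, extended by a fixed spin elsewhere.

Split off the rows of patches one at a time, and then the patches within each row. Lemma~\ref{lem:info} shows that $\KL(\mu\|\pi)=o(1)$ on the union $P$ of the patches. Hence, again on $P$,
\[
\E_\mu\KL(\gamma_U^\sigma\|\pi)=I(P;\partial U)+o(1)=O(r).
\]
By Marton's inequality, $\gamma_U^\sigma$ can be coupled with $\pi$ so that on average $O(\sqrt{mr})=o(m)$ patches disagree. So the local function $\Phi(\sigma)=\cW(\gamma_U^\sigma,\pi)$ satisfies $\mu(\Phi)=o(r^2)$.

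Now fix $r$ and let $L\to\infty$. Any limit of averages of the translates of $\gamma_V^\tau$ is an invariant Gibbs measure, and so equals $\mu$. Thus the expectation of $\Phi$, averaged over all translates of $U$ inside $V$, tends to $\mu(\Phi)$ uniformly in $\tau$. Cut $V$ along every $r$th row and column, with a uniformly random offset. Couple the spins on the cuts arbitrarily. Given those spins the translates of $U$ are independent, and we couple each of them through $\pi$. The expected number of disagreements is at most
\[
O(L^2/r)+O(Lr)+(L/r)^2\bigl(2\mu(\Phi)+o(1)\bigr).
\]
Since $r$ can be arbitrarily large, the lemma follows.
\end{proof}

By convexity, the same bound holds for the marginals on $V$ of any two measures that are Gibbs on $V$.

\section{Arbitrary boundary conditions}\label{sec:worst}
We shall couple two Gibbs distributions along a cut, one site at a time. This requires that the law of the next spin on the cut is nearly determined by the preceding spins (Lemma~\ref{lem:tip}). We begin with two consequences of Lemma~\ref{lem:hamming}.

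\subsection{Strips and polynomial domination}
\begin{lemma}\label{lem:strip}
Fix $\epsilon>0$ and let $h$ be sufficiently large. Let $V$ be a fat set containing the tile $U=(0,\ell)\times(0,h)$. Suppose the top, bottom and left sides of $U$ lie outside $V$, and the left side has no neighbor in $V\setminus U$. If $\tau$ and $\tau'$ differ only on the left side, then the marginals of $\gamma_V^\tau$ and $\gamma_V^{\tau'}$ on $V\setminus U$ are within total variation distance $(1-e^{-\epsilon h})^{\lfloor\ell/(h+3)\rfloor}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hamming} to $(0,h)^2$. It gives a coupling and a column $k<h$ on which the two samples have $o(h)$ disagreements with probability at least $1/2$. On this event, condition both samples on the part of $U$ up to column $k$. By Lemma~\ref{lem:fill}(b), the conditional laws of column $h+2$ of $U$ agree up to a factor $e^{o(h)}$. So that column can be made to agree with probability at least $e^{-\epsilon h}$. If it agrees, everything beyond it can be coupled identically. If not, we condition on it and repeat.
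\end{proof}

\begin{lemma}\label{lem:dom}
There is a constant $K_0$ such that, for every $\tau$ and every function $F\ge0$ of the spins in $D_L$,
\[
\gamma_{D_{9L}}^\tau(F)\le L^{K_0}\mu(F)+o(1)\|F\|_\infty .
\]
Here $o(1)\to0$ as $L\to\infty$, uniformly in $\tau$ and $F$.
\end{lemma}
\begin{proof}
Let $\nu=\gamma^\tau_{D_{9L}}$. By Lemma~\ref{lem:hamming}, $\nu$ and $\mu$ can be coupled with $o(L)$ expected disagreements on some ring $\partial D_r$ with $5L\le r\le8L$. Lemma~\ref{lem:fill}(b) and the joint convexity of relative entropy then give
\begin{equation}\label{eq:kl}
\KL(\nu\|\mu)=o(L)\quad\text{on }D_{4L}.
\end{equation}

\emph{Choosing a typical ring.}
Let $s=\lceil K_1\log L\rceil$ and $g=K_2s$, for large integers $K_1,K_2$ chosen in this order. For $2L\le r\le3L$, surround the top side of $\partial D_r$ by the tile
\[
W=(-r+g,\,r-g)\times(r-s,\,r+s).
\]
Let $a$ be the spins of row $r$ with abscissa in $(-r+g+2,\,r-g-2)$. Let $t$ and $t'$ be the spins on the top and bottom sides of $W$. Under $\mu$, Lemma~\ref{lem:info} gives
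\[
I(a;t,t')\le I(a;t)+I(a,t;t')\le CL^2e^{-cs}.
\]
Let $E_r$ be the event that $\mu(a\mid t,t')>2\mu(a)$. Its probability is at most twice the total variation distance from independence. So $\mu(E_r)\le e^{-cs}$ by Pinsker's inequality, once $K_1$ is large.

Take $m=\lfloor L/(4s)\rfloor$ radii spaced $4s$ apart. If $\theta$ is a small constant multiple of $s$, then \eqref{eq:prod} gives $\mu(\exp(\theta\sum_r\mathbf 1_{E_r}))\le4^m$. By \eqref{eq:kl} and the variational inequality,
\[
\frac1m\sum_r\nu(E_r)\le\frac{o(L)+m\log4}{m\theta}=o(1).
\]
The same holds for the other three sides. Hence there is a radius $r$ for which the union $E$ of the four events has $\nu(E)=o(1)$. Fix this radius, and let $\mathbf a=(a_1,\dots,a_4)$ be the spins on its four shortened sides.

\emph{Comparing the laws on the ring.}
The two ends of $W$ have $O(s)$ sites. By Lemma~\ref{lem:fill}(b), the probability of $a$ given $\partial W$ is therefore at most $e^{Cs}\mu(a\mid t,t')$. The four tiles are independent given their complement, so
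\begin{equation}\label{eq:four}
\nu(\mathbf a,E^c)\le e^{Cs}\prod_i\mu(a_i).
\end{equation}
Slabs of width $g$ separate the top side from the other three, the bottom side from the remaining two, and the left side from the right. By Lemma~\ref{lem:info} and Pinsker's inequality, the set $E'$ on which $\prod_i\mu(a_i)>2\mu(\mathbf a)$ has product measure at most $CLe^{-cg}$. By \eqref{eq:four}, $\nu(E'\setminus E)=o(1)$ when $K_2$ is large.

Only $O(g)$ sites of the ring are missing from $\mathbf a$. So Lemma~\ref{lem:fill}(b) gives $\gamma_{D_r}^\sigma(F)\le e^{Cg}\mu(F\mid\mathbf a)$. Therefore
\[
\nu(F)=\E_\nu\gamma^\sigma_{D_r}(F)\le\sum_{\mathbf a}2e^{Cs}\mu(\mathbf a)\,e^{Cg}\mu(F\mid\mathbf a)+\nu(E\cup E')\|F\|_\infty .
\]
Since $s$ and $g$ are $O(\log L)$, this is the required bound.
\end{proof}

\subsection{Coupling along a cut}
Let $o=(\frac12,0)$, and let $\Sigma_k=\{(\frac12-i,0):1\le i\le k\}$ be the $k$ sites preceding $o$ in its row. Let $p_k(\sigma)$ be the law of $\sigma_o$ under $\mu$ given $\sigma_{\Sigma_k}$. It is defined arbitrarily if the condition has probability zero.

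\begin{lemma}\label{lem:tip}
Let $w$ be sufficiently large, and let $k=w$ or $0\le k\le w/2$. If $\nu$ is Gibbs on $D_{w^2}$ and $X$ is a finite set with $X\cap D_w=\Sigma_k$, then
\[
\E_\nu\bigl\|\nu(\sigma_o\in\cdot\mid\sigma_X)-p_k(\sigma)\bigr\|_{\TV}\le w^{-20}.
\]
\end{lemma}
\begin{proof}
Let $s=\lceil K\log w\rceil$ for a large constant $K$. Put $W=(-w,w)\times(-s,s)$ and $V=W\setminus\Sigma_k$. The set $V$ is fat. Define
\[
\phi(\sigma)=\bigl\|\gamma_V^\sigma(\sigma_o\in\cdot)-p_k(\sigma)\bigr\|_{\TV}.
\]
Since $X$ is disjoint from $V$, it suffices to show that $\nu(\phi)\le w^{-20}$.

We first bound $\mu(\phi)$. Apply Lemma~\ref{lem:strip} to the right end of $W$, using the tile $(1,w)\times(-s,s)$. If $k\le w/2$, apply it to the left end using $(-w,-k)\times(-s,s)$. If $k=w$, apply it separately to the tiles above and below $\Sigma_k$. With $\epsilon=1/(4K)$, we find that the two ends of $W$ affect the law of $\sigma_o$ by at most $e^{-w^{1/3}}$.

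Up to this error, then, the law of $\sigma_o$ under $\gamma_V^\sigma$ equals its law under $\mu$ given $\Sigma_k$ and the top and bottom sides $t,t'$ of $W$. By Lemma~\ref{lem:info}, used twice as in the previous proof,
\[
I(o;t,t'\mid\Sigma_k)\le I(\Sigma_k\cup\{o\};t,t')\le Cw^2e^{-cs}.
\]
So by Pinsker's inequality we can choose $K$ such that $\mu(\phi)\le w^{-2K_0-21}$.

For $L>w$ put $\beta(L)=\max_\tau\gamma^\tau_{D_L}(\phi)$. This is at most $1$ and is non-increasing in $L$. Apply Lemma~\ref{lem:dom} to $F(\sigma)=\gamma^\sigma_{D_L}(\phi)$, which is a function of the spins in $D_{L+1}$ with $\mu(F)=\mu(\phi)$. For large $w$ we get
\[
\beta(10L)\le(L+1)^{K_0}\mu(\phi)+10^{-21}\beta(L).
\]
Iterating $\lfloor\log_{10}w\rfloor-1$ times from $L=w+1$ gives $\nu(\phi)\le\beta(w^2)\le Cw^{-21}$.
\end{proof}

\begin{lemma}\label{lem:infl}
There is a constant $C_0$ such that $\cW(\gamma_R^\tau,\gamma_R^{\tau'})\le C_0$ for every rectangle $R$ and all $\tau,\tau'$ that differ at one site.
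\end{lemma}
\begin{proof}
Place the origin of the grid next to the site where $\tau$ and $\tau'$ differ. We couple the two samples in rounds $j=j_0,j_0+1,\dots$, where $j_0$ is a large constant. Before round $j$, both samples have been revealed on and inside the ring $\partial D_{(j-1)^2}$. Let $\nu,\nu'$ be their conditional laws. We show that they can be made to agree on $\Gamma=R\cap\partial D_{j^2}$ with probability at least $c$.

The set $\Gamma$ consists of at most four straight segments. For $x\in\Gamma$, let $d_x$ be the minimum of $j$ and the distance from $x$ to the nearer end of its segment. Let $\Gamma_0$ be the set of $x$ with $d_x>d_0$, where $d_0<j_0$ is a large constant. Reveal $\Gamma_0$ segment by segment, in order along each segment, coupling each new spin optimally.

Consider the step at $x$, and put $w=\lfloor\sqrt{d_x/3}\rfloor$. Use a symmetry of the grid to move $x$ to $o$, with the preceding sites of its segment on the left. The segment is at $45^\circ$ to the sides of $R$ and extends a distance $d_x$ on both sides of $x$, so $D_{w^2}\subset R$. This tile also avoids the other segments and the region revealed earlier. If $k\le w/2$ sites of the segment have been revealed, apply Lemma~\ref{lem:tip} with $w$ and $k$. Otherwise apply it with both parameters equal to $\lfloor w/2\rfloor$. The lemma compares $\nu$ and $\nu'$ with the same law, so the first disagreement occurs at $x$ with probability at most $Cd_x^{-10}$. Summing over $x$, the samples disagree on $\Gamma_0$ with probability at most $C(d_0^{-9}+j^{-8})\le1/2$.

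Suppose they agree on $\Gamma_0$. Let $A$ consist of $\Gamma\setminus\Gamma_0$ and of those sites of $R\setminus\Gamma$ that lie in no block contained in $R\setminus\Gamma$. Sites of the second kind occur only within a bounded distance of the ends of the segments, so $|A|\le C$. Each unrevealed neighbor of $A$ in $R\setminus A$ lies in a block in $R\setminus\Gamma$, and that block avoids $A$ and the revealed region. The fixed spins adjacent to $A$ are the same in both samples. By Lemma~\ref{lem:fill}(c), any configuration on $A$ that is possible in the first sample has conditional probability at least $c$ in both. This proves the claim about $\Gamma$.

If the samples agree on $\Gamma$, we couple them identically outside it. Otherwise we reveal the rest of $R\cap D_{j^2}$ and continue. The expected number of disagreements is at most $C\sum_jj^4(1-c)^{j-j_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
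We return to the original coordinates. Fix a large integer $r$. A \emph{window} is an $r\times r$ square whose intersection with $R$ is a rectangle, and so has both sides at least $2$. Let $m=O(|R|)$ be the number of windows. The dynamics picks a uniformly random window and resamples its intersection with $R$ from the Gibbs distribution. It is defined on all of $[q]^R$, and $\gamma_R^\tau$ is stationary.

Give a disagreement at $x$ the weight $\omega(x)$, where either $\omega=1$ or $\omega(x)=e^{\operatorname{dist}(x,y)/r}$ for a fixed site $y$. Consider two configurations that differ only at $z$. At least $(r-1)^2$ windows contain $z$, and they remove the disagreement. At most $4r$ windows have $z$ on their outer boundary. By Lemma~\ref{lem:infl}, each of these creates disagreements of expected weight at most $e^2C_0\omega(z)$. Choose $r$ with $(r-1)^2\ge4re^2C_0+1$. By path coupling~\cite{BD}, one step contracts the weighted Wasserstein distance $\cW_\omega$ by the factor $1-1/m$. With $\omega=1$ this proves property~3.

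Now let $\tau,\tau'$ differ at $y$, and take $\omega(x)=e^{\operatorname{dist}(x,y)/r}$. The two dynamics differ in at most $r^2$ windows. Comparing their stationary laws and using Lemma~\ref{lem:infl} again gives
\[
\cW_\omega(\gamma_R^\tau,\gamma_R^{\tau'})\le(1-1/m)\,\cW_\omega(\gamma_R^\tau,\gamma_R^{\tau'})+r^2e^2C_0/m .
\]
So $\cW_\omega(\gamma_R^\tau,\gamma_R^{\tau'})\le C$, and an optimal coupling has a disagreement in $A$ with probability at most $Ce^{-\operatorname{dist}(y,A)/r}$. This is strong spatial mixing. Changing the boundary of a large square one site at a time shows that the Gibbs measure is unique.

It remains to approximate $Z_R^\tau$ within a factor $1\pm\epsilon$. If $R$ has height $2$, we compute it exactly. Otherwise let $R'$ be $R$ without its top line, which has $k$ sites. For $\eta\in[q]^k$, let $Z_i(\eta)$ be the partition function of $R'$ with the values $\eta_1,\dots,\eta_i,*,\dots,*$ on that line and $\tau$ elsewhere. Then
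\[
\frac{Z_R^\tau}{Z_0}=\sum_\eta w(\eta)\prod_{i=1}^k\frac{Z_i(\eta)}{Z_{i-1}(\eta)},
\]
where $w(\eta)$ is the nearest-neighbor weight of the line itself, including its edges to $\partial R$.

The $i$th ratio is the expectation of $J(\eta_i,\sigma_x)$ in $R'$, where $x$ is the site below position $i$. It lies in $[c,C]$ by Lemma~\ref{lem:fill}(b). Intersect $R'$ with the square of radius $\ell=C\log(|R|/\epsilon)$ around $x$, and put $*$ on the new boundary. By strong spatial mixing, this changes the ratio by a factor within $1\pm\epsilon/(3|R|)$. The truncated ratio depends only on $\eta_{i-\ell},\dots,\eta_i$, and dynamic programming computes it in time $q^{O(\ell)}$. A second dynamic program evaluates the sum over $\eta$ in time $kq^{O(\ell)}$. Recursing on $Z_0$ gives an FPTAS.
\end{proof}

\section{Four and five colors}\label{sec:col}
Colorings with $q\ge4$ are fillable. Each site of a block has two neighbors outside it, so at least two colors remain available, and a $4$-cycle can be colored from any lists of size two. By \eqref{eq:basic} and \eqref{eq:lower}, writing $\alpha_n=\sqrt{\Lambda_n}$,
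\begin{equation}\label{eq:test}
\delta(4N,3N)\le\delta(4N,N)^3,\qquad
1+\delta(4N,N)\le\Bigl(\frac{\alpha_N}{\kappa^N}\Bigr)^{8N}\bigl(1+\delta(N,4N)\bigr).
\end{equation}
As $0.37^3<1/19$, it suffices to bound the last expression by $1.37$. The numerical inputs are collected in the next lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:num}
\begin{enumerate}
\item[(a)] For $q=5$: $\kappa\ge13/4$, $Z(3,2)=1949540$ and $34.72\le\alpha_3\le34.73$.
\item[(b)] For $q=4$: $\kappa\ge2.3359$, $Z(3,2)=52908$, $13.25\le\alpha_3\le13.26$ and $70.07\le\alpha_5\le70.09$.
\item[(c)] For $q=4$: apart from the largest, every simple eigenvalue of $T_3$ is at most $4^2$, and every simple eigenvalue of $T_5$ is at most $58^2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:col}]
For $q=5$ take $N=3$. We have $\delta(3,2)\le1949540/34.72^4-1<0.35$, so $\delta(3,12)\le0.35^6<0.002$. The last expression in \eqref{eq:test} is at most $1.002\,(34.73/3.25^3)^{24}<1.33$.

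For $q=4$ take $N=5$. Let $r_n$ be the ratio of the second eigenvalue of $T_n$ to the first. If $\delta(n,m)<1$, then $r_n<1$; if moreover the second eigenvalue is not simple, then $2r_n^m\le\delta(n,m)$. If it is simple, Lemma~\ref{lem:num}(c) applies. Now
\[
\delta(3,2)\le52908/13.25^4-1<0.72 .
\]
So $r_3\le0.6$ in either case, and $\delta(3,5)\le0.72\cdot0.6^3<0.156$. Since $Z(5,3)=Z(3,5)$,
\[
\delta(5,3)\le1.156\cdot13.26^{10}/70.07^6-1<0.65 .
\]
Hence $r_5\le\max\{0.325^{1/3},(58/70.07)^2\}<0.69$, and $\delta(5,20)\le0.65\cdot0.69^{17}<0.002$. The last expression in \eqref{eq:test} is therefore at most
\[
1.002\,(70.09/2.3359^5)^{40}<1.002\cdot1.366<1.37 .
\]
In both cases Theorem~\ref{thm:crit} applies.
\end{proof}

\appendix
\section{Description of the numerical bounds}\label{app}
Here we prove Lemma~\ref{lem:num}. Each integer matrix below is a transfer matrix acting on functions that are constant on symmetry classes of words. Its $(i,j)$ entry counts the words in class $j$ that are compatible with a fixed word in class $i$.

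\paragraph{Lower bounds on $\kappa$.}
We follow~\cite{CW}. Let $P(n,m)$ be the number of colorings of the ordinary $n\times m$ grid graph, and let $\lambda_m=\lim_nP(n,m)^{1/n}$. We have $P(n,m)=\langle\mathbf 1,S_n^{m-1}\mathbf 1\rangle$ for a symmetric non-negative matrix $S_n$, and $\|S_n\|^{1/n}\to\kappa$. The Rayleigh quotients of $\mathbf 1$ and $S_n\mathbf 1$ give $\kappa\ge\lambda_2/\lambda_1$ and $\kappa\ge\lambda_4/\lambda_3$. For $q=5$, $\lambda_2/\lambda_1=13/4$.

For $q=4$, use the classes $\{aba\},\{abc\}$ in width three and $\{abab\},\{abac,abcb\},\{abcd\},\{abca\}$ in width four. The matrices are
\[
\begin{pmatrix}7&10\\5&11\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}7&20&8&6\\5&19&8&7\\4&16&9&8\\3&14&8&11\end{pmatrix}.
\]
The first gives $\lambda_3=9+\sqrt{54}<16.3485$. The classes of the second have sizes in the ratio $1:4:2:2$. With these weights, the Rayleigh quotient of $(58,55,52,50)$ gives $\lambda_4\ge988016/25872>38.1886$. Thus $\kappa>2.3359$.

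\paragraph{Circumference two.}
The entry $A_2(a,a')$ is $1$ exactly when $a$ and $a'$ use disjoint sets of colors. So $A_2$ is symmetric, and its range consists of functions of the set $\{a_1,a_2\}$. Decomposing these under permutations of the colors, its non-zero eigenvalues are those of
\[
\begin{pmatrix}q-1&(q-1)(q-2)\\q-2&(q-2)(q-3)\end{pmatrix},\qquad
-\begin{pmatrix}1&2(q-2)\\1&2(q-3)\end{pmatrix},\qquad(2),
\]
with multiplicities $1$, $q-1$ and $q(q-3)/2$. The second matrix acts on the functions $f(a_1)\mathbf 1[a_1=a_2]$ and $(f(a_1)+f(a_2))\mathbf 1[a_1\ne a_2]$, where $\sum_if(i)=0$. Hence $Z(3,2)=\operatorname{Tr}A_2^6$ equals
\[
46657+3\cdot2041+2\cdot64=52908\quad(q=4),\qquad 1853056+4\cdot24041+5\cdot64=1949540\quad(q=5).
\]

\paragraph{Circumference three.}
Group cyclic words into classes under rotations and permutations of the colors. Let $M_n$ be the action of $A_n$ on functions of the class. Since $A_n^{\mathsf T}$ is $A_n$ composed with a rotation, $T_n$ acts on these functions as $M_n^2$. So $M_n$ has real eigenvalues, and the largest is $\alpha_n$. For the classes of $111,112,123$,
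\[
M_3=\begin{pmatrix}3&18&6\\2&8&2\\1&3&4\end{pmatrix}\quad(q=4),\qquad
M_3=\begin{pmatrix}4&36&24\\3&21&12\\2&12&13\end{pmatrix}\quad(q=5).
\]
The characteristic polynomials are $x^3-15x^2+20x+42$ and $x^3-38x^2+109x+168$. Their largest roots lie in $[13.25,13.26]$ and $[34.72,34.73]$.

\paragraph{Circumference five.}
For $q=4$ there are eleven classes. The table lists a word from each class, the matrix $M_5$, a positive vector $v$, and $M_5v$.
\[
\begin{array}{c|rrrrrrrrrrr|r|r}
\text{word}&\multicolumn{11}{c|}{M_5}&v&M_5v\\\hline
11111&3&30&30&30&30&30&30&30&30&0&0&43485&3047715\\
11112&2&16&16&12&14&12&14&12&10&0&0&20659&1447922\\
11122&2&16&12&10&12&16&10&10&6&6&8&19309&1353338\\
11212&2&12&10&10&4&4&2&2&2&0&0&11014&771916\\
11123&1&7&6&2&12&7&8&6&6&9&8&11419&800279\\
11213&1&6&8&2&7&5&9&6&4&0&0&9225&646519\\
11223&1&7&5&1&8&9&14&6&2&13&6&11488&805126\\
11232&1&6&5&1&6&6&6&7&2&4&4&8309&582343\\
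12123&1&5&3&1&6&4&2&2&2&4&2&5819&407783\\
11234&0&0&3&0&9&0&13&4&4&11&4&6520&456946\\
12134&0&0&4&0&8&0&6&4&2&4&4&4668&327142
\end{array}
\]
The row of a word $a$ is found by classifying the words $a'$ with $a'_i\notin\{a_i,a_{i+1}\}$ for all $i$. There are two checks on the entries. That row sums to $3^k2^{5-k}$, where $k$ is the number of $i$ with $a_i=a_{i+1}$. Also, the matrix becomes symmetric when its rows are multiplied by the class sizes $4,60,60,60,120,\dots,120$. Since $70.07\,v\le M_5v\le70.09\,v$, the bounds on $\alpha_5$ follow.

\paragraph{Simple eigenvalues.}
Let $q=4$ and $n\in\{3,5\}$, and let $f$ be a real eigenvector of $T_n$ for a simple eigenvalue other than the largest. Every symmetry multiplies $f$ by $\pm1$. Rotations have odd order, so they fix $f$. Transpositions of colors are conjugate to one another, so either they all fix $f$ or they all negate it.

In the first case $f$ is a function of the class, and its eigenvalue is at most $\operatorname{Tr}M_n^2-\alpha_n^2$. We have $\operatorname{Tr}M_3^2=185$ and $\operatorname{Tr}M_5^2=5844$, so the eigenvalue is below $10$ or $935$ respectively.

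In the second case, $f$ and $A_n^{\mathsf T}f$ vanish on words that use at most two colors, as one sees by exchanging two unused colors. On the remaining words, the row and column sums of $A_n$ are at most $4$ for $n=3$ and at most $58$ for $n=5$. So the eigenvalue $\|A_n^{\mathsf T}f\|^2/\|f\|^2$ is at most $4^2$ or $58^2$ respectively. This completes the proof of Lemma~\ref{lem:num}.\qed

\end{document}
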